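\documentclass[a4paper,11pt,fleqn]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern,amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{openproblem}{Open problem}
\numberwithin{equation}{section}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\floor}{\lfloor}{\rfloor}
\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}_\infty}
\newcommand{\dif}{\,\mathrm{d}}

\title{Higher integrability for quasiminimizing mappings into a manifold}
\author{Claude}
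\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents $1<p<m$ for which the higher integrability theorem for quasiminimizers of the $p$-energy in dimension $m$ holds for mappings into an arbitrary compact manifold. When $p$ is an integer, including $p=2$, we find an analytical obstruction: there are a compact manifold and a quasiminimizer whose derivative lies in no space $L^{p+\varepsilon}_{\mathrm{loc}}$. When $p$ is not an integer, higher integrability holds for every compact target, without any topological assumption. At integer exponents a power of the logarithm is always gained, and in general nothing more.
\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of vectorial variational problems begins with a gain of integrability. Let $\Omega\subset\R^m$ be open, let $1<p<m$, and let $w\ge0$ belong to $L^s(\Omega)$ for some $s>1$. A map $u\in W^{1,p}(\Omega,\R^\nu)$ is a \emph{quasiminimizer} if, for some $Q\ge1$,
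\begin{equation}\label{qm}
\int_{\{u\ne v\}}\abs{Du}^p\le Q\int_{\{u\ne v\}}\bigl(\abs{Dv}^p+w\bigr)
\end{equation}
for every $v\in W^{1,p}(\Omega,\R^\nu)$ that agrees with $u$ outside a compact subset of $\Omega$. The basic examples are the minimizers of energies
\[
\int_\Omega f(x,u,Du)\dif x,\qquad \abs{\xi}^p-w(x)\le f(x,y,\xi)\le C\abs{\xi}^p+w(x).
\]
After the works of N.~\textsc{Meyers} \cite{Meyers} and F.~\textsc{Gehring} \cite{Gehring}, M.~\textsc{Giaquinta} and E.~\textsc{Giusti} \cite{GG1,GG2} proved that every quasiminimizer satisfies
\begin{equation}\label{hi}
Du\in L^{p+\varepsilon}_{\mathrm{loc}}(\Omega)\quad\text{for some }\varepsilon>0.
\end{equation}
Their proof compares $u$ with a convex combination of $u$ and a constant.

\medbreak
Let now $\N\subset\R^\nu$ be a compact connected smooth submanifold without boundary, and let $W^{1,p}(\Omega,\N)$ be the set of Sobolev maps with values in $\N$ almost everywhere. A \emph{quasiminimizer into $\N$} is a map $u\in W^{1,p}(\Omega,\N)$ that satisfies \eqref{qm} for the competitors $v$ with values in $\N$. Convex combinations are no longer admissible, and the question is whether \eqref{hi} survives. If it does for all quasiminimizers into $\N$, we say that $\N$ has the \emph{higher integrability property} for $p$ and $m$.

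The known answer is topological.

\begin{theorem}\label{t:hkl}
If $\pi_j(\N)\simeq\{0\}$ for $1\le j\le\floor{p-1}$, then $\N$ has the higher integrability property.
\end{theorem}

Theorem~\ref{t:hkl} goes back to R.~\textsc{Hardt}, D.~\textsc{Kinderlehrer} and F.H.~\textsc{Lin} \cite{HKL}. It rests on the extension of traces with a linear estimate \cite{HL}, and assumptions of the same kind recur in later work on constrained problems \cite{Hopper,DF,DFM}. This route cannot reach general targets: by J.~\textsc{Van Schaftingen} \cite{VS}, such an extension exists exactly when $\pi_1(\N),\dots,\pi_{\floor{p-2}}(\N)$ are finite and $\pi_{\floor{p-1}}(\N)$ is trivial.

Two kinds of results hold for every target. S.~\textsc{Luckhaus} \cite{Luckhaus} proved partial H\"older continuity for a large class of minimizers, through a comparison at small energy. For minimizers of $\int\abs{Du}^p$ itself, \eqref{hi} is known, by methods based on the monotonicity formula; see A.~\textsc{Naber}, D.~\textsc{Valtorta} and G.~\textsc{Veronelli} \cite{NVV}. Quasiminimizers have no such formula. To our knowledge, it was not known whether Theorem~\ref{t:hkl} needs any assumption on $\N$, even for $p=2$.

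\medbreak
At integer exponents, some assumption is needed.

\begin{theorem}\label{t:counter}
Let $p$ be an integer with $2\le p<m$. There exist a compact manifold $\N$ and a map $u\in W^{1,p}(\B^m,\N)$ such that
\begin{equation}\label{div}
\int_{B_\rho}\abs{Du}^p\log^{17p}(2+\abs{Du})=\infty\quad\text{for every }0<\rho\le1,
\end{equation}
and
\begin{enumerate}[label=\alph*)]
\item $u$ minimizes $\int_{\B^m}\abs{Du}^p+F(x,u)$ in $W^{1,p}(\B^m,\N)$, for a Carath\'eodory function $F$ with $0\le F(x,y)\le\abs{x}^{-(m+p)/2}$;
\item for a suitable $u_0\in W^{1,p}(\B^m,\T^m)$, the map $(u,u_0)$ is a quasiminimizer into $\N\times\T^m$ with $w=0$.
\end{enumerate}
\end{theorem}

Here $B_\rho$ is the ball of radius $\rho$ centred at the origin, $\B^m=B_1$, and $\T^m=\R^m/\Z^m$. The function $\abs{x}^{-(m+p)/2}$ lies in $L^s(\B^m)$ for $s<2m/(m+p)$. Hence each of a) and b) gives a quasiminimizer for which \eqref{hi} fails.

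The idea behind Theorem~\ref{t:counter} is the analytical obstruction to the extension of traces found by P.~\textsc{Mironescu} and J.~\textsc{Van Schaftingen} \cite[\S2]{MVS}. When the exponent equals the dimension of a disc, each dyadic annulus carrying a topological datum costs a fixed amount of energy, so that the energy counts scales. In \cite{MVS} this makes a bubble of size $\rho$ cost $\log(1/\rho)$, and rescaled copies of such bubbles are assembled into one counterexample. We use the same count in the opposite direction. We build spheres in $\N$ that can only be contracted by travelling a distance $j$ in a covering space. A map can do so with an energy not much larger than $j$, but only by using a number of scales that grows like a power of $j$. Its derivative is then exponentially large somewhere, and this outweighs the polynomial cost of assembling the copies (see Section~\ref{s:obs}).

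\medbreak
Away from the integers, the topology of the target plays no role.

\begin{theorem}\label{t:nonint}
If $1<p<m$ and $p$ is not an integer, then every compact manifold $\N$ has the higher integrability property. The exponent $\varepsilon$ in \eqref{hi} depends only on $m$, $p$, $Q$, $s$ and $\N$.
\end{theorem}

For $p<2$, this is contained in Theorem~\ref{t:hkl}. For $p>2$ it covers, for instance, $\N=\Sp^2$ with $p>3$. The proof (see Section~\ref{s:pos}) does not establish a reverse H\"older inequality on all balls. It shows that the balls on which one might fail accumulate on a set of dimension $m-p$. Generic skeletons of dimension $\floor{p}<p$ miss such a set, and this prevents it from carrying much energy.

Theorems~\ref{t:counter} and \ref{t:nonint} together answer the question.

\begin{corollary}
Let $1<p<m$. All compact manifolds have the higher integrability property if and only if $p$ is not an integer.
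\end{corollary}

By H\"older's inequality and the density theorem for Hausdorff measures, Theorem~\ref{t:nonint} also shows that the set of points $x$ with $\limsup_{r\to0}r^{p-m}\int_{B(x,r)}\abs{Du}^p>0$ has Hausdorff dimension strictly less than $m-p$. This is the exceptional set in partial regularity theorems such as the one of \cite{Luckhaus}.

\medbreak
The logarithm in \eqref{div} is the right scale for the failure.

\begin{theorem}\label{t:log}
If $p$ is an integer with $2\le p<m$, then every quasiminimizer into a compact manifold $\N$ satisfies $\abs{Du}^p\log^\beta(2+\abs{Du})\in L^1_{\mathrm{loc}}(\Omega)$, for some $\beta=\beta(m,p,Q,s,\N)>0$.
\end{theorem}

The manifold of Theorem~\ref{t:counter} has a large fundamental group (see Section~\ref{s:man}). We do not know whether this is necessary.

\begin{openproblem}
Let $3\le p<m$ be an integer. Does every simply connected compact manifold have the higher integrability property?
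\end{openproblem}

\begin{openproblem}
Characterize the fundamental groups of the compact manifolds that have the higher integrability property for $p=2$.
\end{openproblem}

\section{Obstructions to higher integrability}\label{s:obs}

In this section $p$ is an integer with $2\le p<m$. We take the manifold $\N$, the smooth map $\eta:\N\to\R/\Z$ and the number $\delta_0>0$ of Proposition~\ref{p:man}, whose proof is independent of the rest of the paper. For each integer $j\ge2$, that proposition gives a $(C\log j)$-Lipschitz map $G_j:[0,j+2]\times\Sp^{p-1}\to\N$, constant on $\{j+2\}\times\Sp^{p-1}$, with the following property.
\begin{enumerate}[label=(P)]
\item If $v\in C(\overline\B{}^p,\N)$ and $\abs{v-G_j(0,\cdot)}\le\delta_0$ on $\Sp^{p-1}$, then $\eta\circ v$ has a continuous real lifting $H$ such that $\abs{H}\le1$ on $\Sp^{p-1}$ and $\max H\ge j-1$.
\end{enumerate}

We first spread the homotopy $G_j$ over $j$ scales. Write $x=(x',x'')\in\R^{m-p}\times\R^p$. Fix a smooth map $\Xi:\R^m\to\R^p$ that equals $x''$ on $B_{1/2}$, equals a nonzero constant outside a compact subset of $\B^m$, and has $0$ as a regular value. (The last condition is obtained from Sard's theorem and small translations of the domain and the target.) Fix $\kappa\in(0,1/8)$ such that $\{\abs{\Xi}\le\kappa\}$ is compact and contains no critical point of $\Xi$. Set
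\[
\psi_j(y)=G_j\Bigl(\min\Bigl\{j+2,\log^+\frac{\kappa}{\abs{y}}\Bigr\},\frac{y}{\abs{y}}\Bigr)\quad\text{for }y\in\R^p,\qquad \varphi_j=\psi_j\circ\Xi.
\]
The map $\psi_j$ is constant when $\abs{y}\le\kappa e^{-j-2}$, and $\abs{D\psi_j(y)}\le C(\log j)/\abs{y}$. Since the exponent is the dimension, $\int_{\abs{y}<\kappa}\abs{D\psi_j}^p\le Cj\log^pj$. By the coarea formula on $\{\abs{\Xi}\le\kappa\}$ and the pointwise bound elsewhere,
\begin{equation}\label{phi}
\int_{\B^m}\abs{D\varphi_j}^p\le Cj\log^pj\le Cj^{3/2}.
\end{equation}
Moreover, $\varphi_j$ is constant near $\partial\B^m$, and $\varphi_j(x)=G_j(0,x''/\abs{x''})$ on the set
\[
S=\{x:\ \abs{x'}<1/4,\ 1/8<\abs{x''}<1/4\}.
\]

Any map with a comparable energy that stays close to $\varphi_j$ on $S$ has to concentrate.

\begin{proposition}\label{p:lower}
For every $M>0$ there is $c>0$ such that, if $j$ is large enough and $v\in W^{1,p}(\B^m,\N)$ satisfies
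\[
\int_{\B^m}\abs{Dv}^p+j^{2p}\int_S\abs{v-\varphi_j}^p\le Mj^{3/2},
\]
then $\int_{\B^m}\abs{Dv}^p\log^{17p}(2+\abs{Dv})\ge cj^{5p}$.
\end{proposition}

\begin{proof}
Put $\beta=17p$. Let $x'$ be such that $\abs{x'}<1/4$ and $v(x',\cdot)$ is a Sobolev map on $\Delta=\{\abs{x''}<1/4\}$. Write $g=\abs{Dv}(x',\cdot)$, extended by zero outside $\Delta$, and
\[
E=\int_\Delta g^p,\qquad I=\int_\Delta g^p\log^\beta(2+g).
\]
For half of the points $x'$, in measure, we have
\begin{equation}\label{slice}
E+j^{2p}\int_{1/8<\abs{x''}<1/4}\abs{v-\varphi_j}^p(x',\cdot)\le Cj^{3/2}.
\end{equation}
It suffices to show that $I\ge cj^{5p}$ for these points, and we may assume that $I<\infty$.

We use a logarithmic estimate in the spirit of H.~\textsc{Brezis} and S.~\textsc{Wainger} \cite{BW}. Given $y\in\Delta$, let $A_i=\{z:2^{-i-1}<\abs{z-y}\le2^{-i}\}$ and $T_i=\int_{A_i}g(z)\abs{z-y}^{1-p}\dif z$. H\"older's inequality gives $T_i\le C(\int_{A_i}g^p)^{1/p}$. Treating separately the sets where $g\le2^{i/2}$ and where $g>2^{i/2}$, we also get, for $i\ge1$,
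\[
T_i\le C2^{-i/2}+Ci^{-\beta/p}\Bigl(\int_{A_i}g^p\log^\beta(2+g)\Bigr)^{1/p}.
\]
Hence, for every integer $n\ge1$,
\begin{equation}\label{pot}
\sum_{0\le i<n}T_i\le Cn^{\frac{p-1}{p}}E^{\frac1p},\qquad
\sum_{i\ge n}T_i\le C2^{-n/2}+Cn^{\frac{p-1-\beta}{p}}I^{\frac1p}.
\end{equation}
The second bound tends to zero uniformly in $y$. By the usual estimate of a Sobolev function by the Riesz potential of its gradient, the averages of $v(x',\cdot)$ on small balls converge locally uniformly. We may thus take $v(x',\cdot)$ to be continuous.

By \eqref{slice}, there is $\sigma\in(1/8,1/4)$ such that the restriction $f$ of $(v-\varphi_j)(x',\cdot)$ to the sphere $\{\abs{x''}=\sigma\}$ satisfies $\norm{f}_{W^{1,p}}\le Cj^{3/(2p)}$ and $\norm{f}_{L^p}\le Cj^{3/(2p)-2}$. The Gagliardo--Nirenberg inequality in dimension $p-1$ yields
\[
\norm{f}_{L^\infty}\le C\norm{f}_{W^{1,p}}^{1-1/p}\norm{f}_{L^p}^{1/p}\le Cj^{-1/(2p)}\le\delta_0
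\]
for large $j$. Property (P) then provides a function $H$ on $\{\abs{x''}\le\sigma\}$ with $\abs{DH}\le Cg$, such that $(H-1)^+$ vanishes on the boundary and is at least $j-2$ at some point $y$. Therefore $j-2\le C\sum_{i\ge0}T_i$.

We take $n=\ceil{j^{1/4}}$ in \eqref{pot}. The first sum is at most $Cj^{(p+5)/(4p)}\le Cj^{7/8}$. For large $j$, it follows that $I\ge cj^pn^{\beta-p+1}\ge cj^{5p}$.
\end{proof}

We now assemble rescaled copies of the maps $\varphi_j$. In \cite{MVS,MoVS} the copies are glued directly. Here we need a minimizer, so we impose them through a penalization.

\begin{proof}[Proof of Theorem~\ref{t:counter} a) and of \eqref{div}]
Let $\gamma=(m-p)/(2p)$, $w(x)=\abs{x}^{-p(1+\gamma)}=\abs{x}^{-(m+p)/2}$ and $W=\int_{\B^m}w$. Starting from $r_0=1$ and $j_0=1$, we choose integers $j_n$ inductively so large that, with $r_n=j_n^{-2/\gamma}$,
\begin{equation}\label{choice}
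j_{n+1}\ge2j_n,\qquad r_{n+1}\le r_n/32,\qquad r_n^{p-m}W\le j_{n+1}^{3/2}.
\end{equation}
Then $r_n^{m-p}=j_n^{-4p}$, and the numbers $e_n=r_n^{m-p}j_n^{3/2}$ satisfy $e_{n+1}\le e_n/2$. For $n\ge1$, define
\[
F_n(x,y)=r_n^{-p(1+\gamma)}\,\mathbf 1_S(x/r_n)\,\frac{\abs{y-\varphi_{j_n}(x/r_n)}^p}{(\operatorname{diam}\N)^p}.
\]
These functions are supported in the disjoint shells $\{r_n/8\le\abs{x}\le r_n\}$, and $F=\sum_nF_n$ satisfies $0\le F\le w$. Let
\[
J_n(v)=\int_{\B^m}\Bigl(\abs{Dv}^p+\sum_{1\le i\le n}F_i(x,v)\Bigr),\qquad J=\sup_nJ_n.
\]
By the direct method, $J_n$ has a minimizer $u_n$ in $W^{1,p}(\B^m,\N)$. The minimal values $\lambda_n$ increase with $n$, and comparison with a constant gives $\lambda_n\le W$.

\emph{Energy near the origin.} We claim that if $J_n(v)\le\lambda_n+e$ and $\int\abs{Dv}^p\le W$, then
\begin{equation}\label{mono}
\int_{B_{4r_{n+1}}}\abs{Dv}^p\le e+32^{m-p}e_{n+1}.
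\end{equation}
Indeed, $J_n$ has no potential term in $B_{r_n/8}$. Let $E(\rho)=\int_{B_\rho}\abs{Dv}^p$. Comparing $v$ with the map equal to $v(\rho x/\abs{x})$ in $B_\rho$, we find that $E(\rho)\le e+\rho E'(\rho)/(m-p)$ for almost every $\rho<r_n/8$. Thus $\rho^{p-m}(E(\rho)-e)$ is nondecreasing, and \eqref{mono} follows from \eqref{choice}.

\emph{The cost of one more copy.} We claim that, with $C_0$ independent of $n$,
\begin{equation}\label{step}
\lambda_{n+1}\le\lambda_n+C_0e_{n+1}.
\end{equation}
Write $r=r_{n+1}$. We use the opening construction of H.~\textsc{Brezis} and Y.Y.~\textsc{Li} \cite{BL}. Let $\Phi$ be smooth, with $\Phi=0$ on $B_{5r/2}$, $\Phi(x)=x$ outside $B_{3r}$, $\abs{\Phi(x)}\le\abs{x}$ and $\abs{D\Phi}\le C$. Averaging over $a\in B_{r/2}$, we find a point $a$ such that $x\mapsto u_n(a+\Phi(x-a))$ is a Sobolev map whose energy in $B_{4r}$ is at most $C\int_{B_{4r}}\abs{Du_n}^p$. By \eqref{mono} with $e=0$, this is at most $Ce_{n+1}$. The new map equals $u_n$ outside $B_{4r}$ and is constant on $B_{2r}$. We replace it by $\varphi_{j_{n+1}}(x/r)$ in $B_r$, and we join the two constants along a geodesic of $\N$ in $B_{2r}\setminus B_r$. By \eqref{phi}, this adds at most $Ce_{n+1}$ to the energy. The term $F_{n+1}$ vanishes on the resulting map, and \eqref{step} follows.

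\emph{Conclusion.} Let $u$ be the weak limit of a subsequence of $(u_n)$. By lower semicontinuity, $J_n(u)\le\lim_i\lambda_i$ for every $n$. Hence $u$ minimizes $J$, which is a). By \eqref{step},
\[
J_n(u)+\int_{\B^m}F_{n+1}(x,u)\le J(u)\le\lambda_n+2C_0e_{n+1}.
\]
Since $J_n(u)\ge\lambda_n$, this inequality and \eqref{mono} give
\[
\int_{B_{r_{n+1}}}\abs{Du}^p+\int_{\B^m}F_{n+1}(x,u)\le Ce_{n+1}.
\]
As $r_{n+1}^{-p\gamma}=j_{n+1}^{2p}$, the map $v(x)=u(r_{n+1}x)$ satisfies the assumption of Proposition~\ref{p:lower} with $j=j_{n+1}$ and with $M$ independent of $n$. Scaling back, we obtain for large $n$
\[
\int_{B_{r_{n+1}}}\abs{Du}^p\log^{17p}(2+\abs{Du})\ge c\,r_{n+1}^{m-p}j_{n+1}^{5p}=c\,j_{n+1}^p .
\]
The right-hand side is unbounded and $r_n\to0$, which proves \eqref{div}.
\end{proof}

The weight $w$ can itself be produced by a quasiminimizer, namely the unbounded map of E.~\textsc{De Giorgi} \cite{DG}.

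\begin{proof}[Proof of Theorem~\ref{t:counter} b)]
Let $u_0(x)=x/\abs{x}^{1+\gamma}$ modulo $\Z^m$. With $\omega=x/\abs{x}$ and $\alpha=(p-1)(1+\gamma)$, we have $Du_0=\abs{x}^{-1-\gamma}(\mathrm{Id}-(1+\gamma)\,\omega\otimes\omega)$. Set
\[
\sigma=\abs{x}^{-\alpha}\bigl((m-1-\alpha)\,\mathrm{Id}+\alpha\,\omega\otimes\omega\bigr).
\]
Direct computation shows that $\operatorname{div}\sigma=0$ away from the origin, and that
\[
\sigma:Du_0=(m-1)p\gamma\,w,\qquad\abs{\sigma}\le Cw^{1-1/p},\qquad\abs{Du_0}^p\le Cw.
\]
Since $\sigma\in L^{p/(p-1)}(\B^m)$ and points have zero $p$-capacity, $\int\sigma:D\zeta=0$ for every $\zeta\in W^{1,p}_0(\B^m,\R^m)$.

Let $(v,v_0)$ be a competitor for $(u,u_0)$, and let $K$ be the set where the two maps differ. Because $p\ge2$, the map $v_0-u_0\in W^{1,p}(\B^m,\T^m)$ has a lifting in $W^{1,p}(\B^m,\R^m)$ \cite{BBM}. This lifting is constant near $\partial\B^m$, and $Dv_0=Du_0$ almost everywhere outside $K$. Therefore
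\[
(m-1)p\gamma\int_Kw=\int_K\sigma:Dv_0\le C\Bigl(\int_Kw\Bigr)^{1-1/p}\Bigl(\int_K\abs{Dv_0}^p\Bigr)^{1/p},
\]
that is, $\int_Kw\le C\int_K\abs{Dv_0}^p$. By a), $\int_K\abs{Du}^p\le\int_K(\abs{Dv}^p+w)$. We conclude that
\[
\int_K\bigl(\abs{Du}^p+\abs{Du_0}^p\bigr)\le C\int_K\bigl(\abs{Dv}^p+\abs{Dv_0}^p\bigr).\qedhere
\]
\end{proof}

\section{Construction of competitors and gain of integrability}\label{s:pos}

In this section $1<p<m$, the compact manifold $\N$ is arbitrary, and $u$ is a quasiminimizer into $\N$. We write $\mu(E)=\int_E\abs{Du}^p$, and we set
\[
k=\floor{p},\qquad\ell=\ceil{p}-1,\qquad q=(\ell+p)/2,\qquad L=4\sqrt m.
\]
Thus $1\le\ell<q<p<k+1$, and $\ell=k$ exactly when $p$ is not an integer. For a ball $B$, we denote by $r$ its radius and by $LB$ the concentric ball of radius $Lr$. The Hausdorff content $\Hc^a(A)$ is the infimum of $\sum_ir_i^a$ over the coverings of $A$ by balls of radii $r_i$.

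Our competitors are built on generic skeletons, as in B.~\textsc{White} \cite{White} and S.~\textsc{Luckhaus} \cite{Luckhaus}. The additional requirement is that the skeleton avoid a given thin set.

\begin{proposition}\label{p:comp}
For every $\delta>0$ there are $\tau>0$ and $C$, depending on $\delta$, $m$, $p$, $Q$ and $\N$, such that the following holds for every ball $B$ with $LB\subset\Omega$ and every Borel set $A$.
\begin{enumerate}[label=\alph*)]
\item If $\Hc^{m-k}(A\cap LB)\le\tau r^{m-k}$, then
\[
\mu(B)\le\delta\mu(LB)+C\mu(LB\setminus A)+Q\int_{LB}w.
\]
\item If $\Hc^{m-\ell}(A\cap LB)\le\tau r^{m-\ell}$ and $I:=\bigl(r^{q-m}\int_{LB\setminus A}\abs{Du}^q\bigr)^{1/q}\le\tau$, then
\[
\mu(B)\le\delta\mu(LB)+Cr^{m-p}I^p+Q\int_{LB}w.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling, we may assume that $B=B_1$. Let $n$ be a large integer and $h=1/n$. Constants denoted by $C'$ do not depend on $n$.

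\emph{Choice of a grid.} There is $i\in\{n+1,\dots,2n\}$ such that the shell $\{(i-2)h\le\abs{x}_\infty\le(i+1)h\}$ has $\mu$-measure at most $4\mu(LB)/n$. For $z$ uniformly distributed in $[0,h]^m$, let $X=z+[-ih,ih]^m$, divided into cubes of side $h$. Then $B\subset X\subset LB$. We call \emph{cells} the closed faces of these cubes, and we denote by $X^d$ the union of the cells of dimension $d$. For almost every $z$, the restriction of $u$ to each cell belongs to $W^{1,p}$, its derivative is the tangential part of $Du$, and its trace on each face is the restriction of $u$ to that face (see \cite{White} and \cite[\S3]{HangLin}).

By Fubini's theorem, the expectation of $h^{m-d}\int_{X^d}g$ is at most $C'\int_{LB}g$ for every Borel function $g\ge0$. In the same way, the expectation of
\[
\Sigma=\sum_{F\cap\partial X\ne\emptyset}h^{m-\dim F}\int_F\abs{Du}^p,
\]
where $F$ runs over the cells, is at most $C'\mu(LB)/n$. The probability that $X^d$ meets a given ball of radius $\rho$ is at most $C'(\rho/h)^{m-d}$. Take $d=k$ and $g=\abs{Du}^p\mathbf 1_{LB\setminus A}$ in case a), and $d=\ell$ and $g=\abs{Du}^q\mathbf 1_{LB\setminus A}$ in case b). If $\tau$ is small in terms of $n$, Markov's inequality gives a point $z$ such that
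\begin{equation}\label{grid}
X^d\cap A=\emptyset,\qquad h^{m-d}\int_{X^d}g\le C'\int_{LB}g,\qquad\Sigma\le C'\mu(LB)/n.
\end{equation}

\emph{Homogeneous extension.} Suppose that an $\N$-valued Sobolev map $v$ is given on $X^k\cup\partial X$, with $v=u$ on $\partial X$. We extend it to the remaining cells $F$, by increasing dimension, homogeneously from the centre of $F$. Since $\dim F>p$, the extension belongs to $W^{1,p}(F,\N)$ and $\int_F\abs{Dv}^p\le C'h\int_{\partial F}\abs{Dv}^p$. Setting $v=u$ outside $X$, we obtain a competitor, and \eqref{qm} gives
\begin{equation}\label{test}
\mu(B)\le Q\int_X(\abs{Dv}^p+w)\le QC'\Bigl(h^{m-k}\int_{X^k}\abs{Dv}^p+\Sigma\Bigr)+Q\int_{LB}w.
\end{equation}

\emph{Case a).} We take $v=u$ on $X^k$. The conclusion follows from \eqref{grid} and \eqref{test} once $n$ is large enough.

\emph{Case b).} The set $X^\ell$ is connected and $q>\ell$. By Morrey's embedding and \eqref{grid}, there is $b\in\N$ such that $\abs{u-b}\le C(n)I$ on $X^\ell$. On $X^\ell$, set $U=b+\chi\,(u-b)$, where $\chi=(1-\operatorname{dist}(\cdot,\partial X)/h)^+$. Then $U=u$ on $X^\ell\cap\partial X$, and $U=b$ on the cells that do not meet $\partial X$. Hence
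\[
h^{m-\ell}\int_{X^\ell}\abs{DU}^p\le C'\Sigma+C(n)I^p.
\]
If $p$ is an integer, we extend $U$ to each $k$-dimensional cell $F\not\subset\partial X$ by interpolating linearly, along the rays from the centre of $F$, between $U\vert_{\partial F}$ and its mean value. Poincar\'e's inequality on $\partial F$ gives $\int_F\abs{DU}^p\le C'h\int_{\partial F}\abs{DU}^p$. In both cases $\abs{U-b}\le C(n)\tau$. For small $\tau$, we may therefore define $v$ on the cells of $X^k$ not contained in $\partial X$ as the nearest point projection of $U$ onto $\N$. Then $h^{m-k}\int_{X^k}\abs{Dv}^p\le C'\Sigma+C(n)I^p$. We conclude by \eqref{grid} and \eqref{test}, fixing first $n$ and then $\tau$.
\end{proof}

We shall use Whitney coverings in the following form. For a bounded open set $G\subset\R^m$, there are balls $B_i=B(x_i,r_i)$ covering $G$, with $2Lr_i=\operatorname{dist}(x_i,\R^m\setminus G)$, such that no point lies in more than $n_0=n_0(m)$ of the balls $LB_i$.

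Given $a\in[1,m]$ and $\Gamma\ge1$, we say that a ball $B$ with $LB\subset\Omega$ is \emph{$(a,\Gamma)$-good} if
\begin{equation}\label{good}
\mu(B)\le\frac{\mu(LB)}{2n_0}+\Gamma\Bigl(\mu(LB\setminus A)+\int_{LB}w\Bigr)
\end{equation}
for every Borel set $A$ with $\Hc^a(A\cap LB)\le\tau_0r^a$. The constant $\tau_0$ is fixed by the next statement.

\begin{proposition}\label{p:good}
There are $\tau_0,\varepsilon_0>0$ and $\Gamma_0\ge1$, depending on $m$, $p$, $Q$ and $\N$, such that for every ball $B$ with $LB\subset\Omega$:
\begin{enumerate}[label=\arabic*.]
\item $B$ is $(m-k,\Gamma_0)$-good;
\item if $r^{p-m}\mu(LB)\le\Lambda$ with $\Lambda\ge1$, then $B$ is $(m-\ell,\Gamma_0\Lambda)$-good;
\item if $r^{p-m}\mu(LB)\le\varepsilon_0$, then $B$ is $(m,\Gamma_0)$-good.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Proposition~\ref{p:comp} with $\delta=1/(4n_0)$, and we take $\tau_0\le\tau$. The first assertion is then case a).

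By H\"older's inequality, $I^p\le Cr^{p-m}\mu(LB\setminus A)$. We choose $\varepsilon_0$ such that $I\le\tau$ whenever $r^{p-m}\mu(LB\setminus A)\le\varepsilon_0$. If this last inequality holds, then \eqref{good} follows from case b). If it fails and $r^{p-m}\mu(LB)\le\Lambda$, then $\mu(B)\le(\Lambda/\varepsilon_0)\mu(LB\setminus A)$. This proves the second assertion.

For the third one, we apply case b) with the empty set in place of $A$. If $\Hc^m(A\cap LB)\le\tau_0r^m$, then H\"older's inequality on $LB\setminus A$ and on $LB\cap A$ gives
\[
r^m\Bigl(r^{-m}\int_{LB}\abs{Du}^q\Bigr)^{p/q}\le C\mu(LB\setminus A)+C\tau_0^{p/q-1}\mu(LB).
\]
It remains to take $\tau_0$ small enough.
\end{proof}

The theorems are local, so we assume from now on that $\overline{B_2}\subset\Omega$, and we replace $\mu$ by its restriction to $B_2$. Consider the open level sets of the fractional maximal functions,
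\[
G_a(t)=\Bigl\{x\in\R^m:\ \sup_{\rho>0}\rho^{-a}\mu(B(x,\rho))>t\Bigr\}.
\]
The next estimate combines a good-$\lambda$ argument with the hole-filling device of K.-O.~\textsc{Widman} \cite{Widman}.

\begin{proposition}\label{p:decay}
Let $a\in[1,m]$ and $1\le R'<R\le2$. There are $c>0$, depending only on $m$, $s$ and $\tau_0$, and $C$ and $t_0$, independent of $\Gamma$, such that for $t\ge t_0$ and $\Gamma\ge1$,
\[
\mu(G_a(t)\cap B_{R'})\le Ct^{-c/\Gamma}+C\,\Gamma t^{-c}+2\mu(Z).
\]
Here $Z$ is the union of the balls $B$ that are not $(a,\Gamma)$-good and satisfy $LB\subset B_R$ and $r\le Ct^{-1/(2m)}$.
\end{proposition}

\begin{proof}
By Vitali's covering lemma, $\Hc^a(G_a(t))\le C/t$, and so $\abs{G_a(t)}\le Ct^{-m/a}$. Consequently the Whitney balls $B_i$ of $G_a(t)$ have radii $r_i\le Ct^{-1/a}$, and $\int_{G_a(t)\cap B_2}w\le Ct^{-(1-1/s)}$ for $t\ge1$.

There is a point outside $G_a(t)$ at distance $2Lr_i$ from the centre of $B_i$. Hence $\mu(B(x,\rho))\le(4L)^mt\rho^a$ for $x\in LB_i$ and $\rho\ge r_i$. If $K\ge(4L)^m$, each point $x\in G_a(Kt)\cap LB_i$ therefore satisfies $\mu(B(x,\rho))>Kt\rho^a$ for some $\rho<r_i$. Vitali's lemma gives
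\[
\Hc^a(G_a(Kt)\cap LB_i)\le\frac{C(m)\,\mu((L+1)B_i)}{Kt}\le\frac{C(m)}{K}\,r_i^a.
\]
We fix $K=K(m,\tau_0)$ such that the right-hand side is at most $\tau_0r_i^a$.

Let $R_j=R'+C_1K^{-j/a}$. We take $C_1$ so large that $LB_i\subset B_{R_j}$ for each Whitney ball $B_i$ of $G_a(K^j)$ that meets $B_{R_{j+1}}$. Let $\phi_j=\mu(G_a(K^j)\cap B_{R_j})$. Given a large $t$, let $J$ be the integer with $K^J\le t<K^{J+1}$. For $J/2\le j<J$, we have $R_j\le R$, and those of the above balls that are not good are contained in $Z$. We sum \eqref{good} over the good ones, with $A=G_a(K^{j+1})$, and we obtain
\[
\phi_{j+1}\le\tfrac12\phi_j+n_0\Gamma(\phi_j-\phi_{j+1})+e,\qquad e=C\,\Gamma t^{-(1-1/s)/2}+\mu(Z).
\]
With $\theta=1/(2+2n_0\Gamma)$, this reads $\phi_{j+1}\le(1-\theta)\phi_j+2\theta e$. By iteration,
\[
\mu(G_a(t)\cap B_{R'})\le\phi_J\le(1-\theta)^{J/2-1}\mu(B_2)+2e.\qedhere
\]
\end{proof}

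\begin{proof}[Proof of Theorems~\ref{t:nonint} and \ref{t:log}]
Below, $t$ is large, and the exponent $c>0$ may change from line to line but depends only on $m$, $p$, $Q$, $s$ and $\N$.

By the first assertion of Proposition~\ref{p:good}, the set $Z$ is empty when $a=m-k$ and $\Gamma=\Gamma_0$. Proposition~\ref{p:decay} thus gives
\begin{equation}\label{d1}
\mu(G_{m-k}(t)\cap B_{7/4})\le Ct^{-c}.
\end{equation}

Next, set $\Psi(t)=t$ if $p$ is not an integer and $\Psi(t)=\log t$ if it is. We claim that
\begin{equation}\label{d2}
\mu(G_{m-\ell}(t)\cap B_{3/2})\le C\Psi(t)^{-c}.
\end{equation}
If $p$ is not an integer, then $\ell=k$ and this is \eqref{d1}. If $p$ is an integer, we apply Proposition~\ref{p:decay} with $a=m-\ell$, $R=7/4$ and $\Gamma=\Gamma_0\Lambda$. By the second assertion of Proposition~\ref{p:good}, a ball $B$ that is not good satisfies $r^{p-m}\mu(LB)>\Lambda$. Since $k=p$, it lies in $G_{m-k}(\Lambda/C)$. Using \eqref{d1}, we get for large $\Lambda$
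\[
\mu(G_{m-\ell}(t)\cap B_{3/2})\le Ct^{-c/\Lambda}+C\Lambda t^{-c}+C\Lambda^{-c},
\]
and the choice $\Lambda=(\log t)^{1/2}$ proves \eqref{d2}.

Finally, we apply Proposition~\ref{p:decay} with $a=m$, $R=3/2$ and $\Gamma=\Gamma_0$. By the third assertion of Proposition~\ref{p:good}, each ball $B$ in the definition of $Z$ satisfies
\[
r^{\ell-m}\mu(LB)>\varepsilon_0r^{\ell-p}\ge t^{(p-\ell)/(2m)}/C.
\]
Hence $Z\subset G_{m-\ell}(t^{(p-\ell)/(2m)}/C)\cap B_{3/2}$, and \eqref{d2} gives $\mu(G_m(t)\cap B_1)\le C\Psi(t)^{-c}$. By Lebesgue's differentiation theorem,
\[
\int_{B_1\cap\{\abs{Du}>t\}}\abs{Du}^p\le C\Psi(t)^{-c}.
\]
Integrating in $t$, we find that $\abs{Du}^p\,\Psi(2+\abs{Du})^{c/2}\in L^1(B_1)$. This proves both theorems.
\end{proof}

\section{Manifolds on which the obstruction occurs}\label{s:man}

It remains to construct the target used in Section~\ref{s:obs}. Discs that must go far from their boundary have been studied in geometric group theory, notably by M.~\textsc{Bridson} and T.~\textsc{Riley} \cite{BR}; we also need them to be thin. Our example combines the exponential distortion in the Baumslag--Solitar group with the device by which G.~\textsc{Baumslag} \cite{Baumslag} derives infinitely many relations from a single one by conjugation. The passage from a complex to a manifold is the usual one, as in \cite[\S4]{MVS}.

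\begin{proposition}\label{p:man}
Let $p\ge2$ be an integer. There are a compact connected manifold $\N$, a smooth map $\eta:\N\to\R/\Z$ and constants $\delta_0,C>0$ such that, for every integer $j\ge2$, there is a $(C\log j)$-Lipschitz map $G_j:[0,j+2]\times\Sp^{p-1}\to\N$ that is constant on $\{j+2\}\times\Sp^{p-1}$ and has property \textup{(P)}.
\end{proposition}

\begin{proof}
\emph{The complex.} Let $Y$ be the quotient of $\R/\Z\times[0,1]$ by the relation $(x,1)\sim(2x,0)$, with base point $(0,0)$. Let $a$ be the loop $a(x)=(x,0)$. It has infinite order in the Baumslag--Solitar group $\pi_1(Y)$.

Let $X_0$ be obtained from $Y\times\R/\Z$ by attaching a torus $(\R/\Z)^2$, the point $(\tau,0)$ of the torus being identified with $(a(-\tau),\tau)$. We denote by $t$ the loop $\tau\mapsto(a(0),\tau)$, by $c_\tau$ the loop $\{\tau\}\times\R/\Z$ in the torus, and we set $c=c_0$. The loops $t$ and $c$ form a wedge of two circles $\Theta\subset X_0$. Fix a point $*\in\Sp^{p-1}$, and let
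\[
X=X_0\cup(\Theta\times\Sp^{p-1}),\qquad\text{with }\Theta\times\{*\}\text{ identified with }\Theta.
\]
All the gluings are piecewise linear and finite-to-one, so $X$ is a compact polyhedron. It retracts onto $X_0$ by projecting $\Theta\times\Sp^{p-1}$ onto $\Theta$. The coordinate $\tau$ defines a map $X_0\to\R/\Z$, and composing it with this retraction gives $\eta_X:X\to\R/\Z$.

By van Kampen's theorem, $\pi_1(X_0)$ is obtained from $\pi_1(Y)\times\langle t\rangle$ by adding a generator $c$ that commutes with $a^{-1}t$. Thus
\[
\pi_1(X_0)=\bigl(\pi_1(Y)*\langle c\rangle\bigr)\rtimes\langle t\rangle,\qquad t^ict^{-i}=a^ica^{-i}\quad\text{for }i\in\Z.
\]
The elements $a^ica^{-i}$ freely generate a subgroup of the free product, because $a$ has infinite order. Hence $t$ and $c$ freely generate a subgroup of $\pi_1(X_0)$. In other words, the preimage $\widetilde\Theta$ of $\Theta$ in the universal covering $\widetilde X_0$ is a disjoint union of trees.

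\emph{Spheres associated with paths.} Let $D=\overline\B{}^{p-1}$, and let $\pi:D\to\Sp^{p-1}$ be a Lipschitz map of degree one with $\pi(\partial D)=\{*\}$. We identify $\overline\B{}^p$ with $[0,1]\times D$ through a bi-Lipschitz homeomorphism. To a path $\gamma:[0,1]\to X_0$ with endpoints in $\Theta$, we associate the map $R(\gamma):\Sp^{p-1}\to X$ given by
\[
R(\gamma)(\sigma,z)=
\begin{cases}
\gamma(\sigma),&\text{if }z\in\partial D,\\
(\gamma(\sigma),\pi(z)),&\text{if }\sigma\in\{0,1\}.
\end{cases}
\]
A Lipschitz homotopy of such paths induces a homotopy of these maps with a comparable Lipschitz constant. If $\gamma$ lies in $\Theta$, the second formula extends $R(\gamma)$ to the whole ball.

\emph{A thin contraction.} Let $n=\ceil{\log_2j}$. Define $\omega:\R\times[0,n]\to Y$ by $\omega(x,\sigma)=(2^{\floor{\sigma}}x,\sigma-\floor{\sigma})$. For $\rho\in[0,j]$, let $\alpha_\rho$ be the image under $\omega$ of the broken line through
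\[
(0,n),\qquad(0,0),\qquad(2^{-n}\rho,0),\qquad(2^{-n}\rho,n),
\]
each segment being run in time $1/3$. This path joins $a(0)$ to $a(\rho)$. It is $Cn$-Lipschitz, and it depends on $\rho$ in a $C$-Lipschitz way. The loop $\alpha_0$ is a path followed by its reverse, and so $\alpha_j$ is homotopic to $a^j$.

For $\tau\in[0,j]$, let $\gamma_\tau$ be the loop that follows $\alpha_{j-\tau}$ in $Y\times\{\tau\}$, then $c_\tau$, and then $\alpha_{j-\tau}$ backwards. This makes sense because $\alpha_{j-\tau}$ ends at $a(-\tau)$, and the base point $t(\tau)$ of $\gamma_\tau$ belongs to $\Theta$. We define $G_j(\tau,\cdot)=R(\gamma_\tau)$ for $\tau\in[0,j]$. For $\tau\in[j,j+1]$, we contract $\alpha_0$ along itself, which deforms $R(\gamma_j)$ into $R(c)$. For $\tau\in[j+1,j+2]$, we use a fixed Lipschitz contraction of $R(c)$. The resulting map $G_j$ is $(C\log j)$-Lipschitz.

\emph{All fillings go far.} Let $f\in C(\overline\B{}^p,X)$ be an extension of $R(\gamma_0)$. Since $\eta_X\circ R(\gamma_0)=0$, the map $\eta_X\circ f$ has a real lifting that vanishes on $\Sp^{p-1}$. We claim that this lifting takes the value $j$.

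The space $\widetilde X=\widetilde X_0\cup(\widetilde\Theta\times\Sp^{p-1})$ is a covering of $X$, and $f$ has a lifting $\tilde f$ to it. The loop $\gamma_0$ represents $a^jca^{-j}=t^jct^{-j}$. The corresponding lifting of $\gamma_0$ therefore joins two vertices $x_0$ and $x_1$ of the same tree $\mathcal T\subset\widetilde\Theta$, and the arc of $\mathcal T$ between them is labelled by $t^jct^{-j}$. Let $y$ be the midpoint of the edge labelled by $c$, and let $\mathcal T_1$ be the component of $\mathcal T\setminus\{y\}$ that contains $x_1$. Define
\[
P:\widetilde X\setminus(\{y\}\times\Sp^{p-1})\to\Sp^{p-1}
\]
as the projection onto the second factor on $\mathcal T_1\times\Sp^{p-1}$, and as the constant $*$ elsewhere. This map is continuous. On $\Sp^{p-1}$, the map $P\circ\tilde f$ equals $\pi$ on $\{1\}\times D$ and $*$ elsewhere, so it has degree $\pm1$ and no continuous extension to the ball. Hence $\tilde f$ meets $\{y\}\times\Sp^{p-1}$. On this set, the lifting of $\eta_X$ that vanishes at $x_0$ equals $j$, and the claim follows.

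\emph{The manifold.} We embed $X$ as a polyhedron in a Euclidean space, and we take a compact connected neighbourhood $V$ of $X$, with smooth boundary, that retracts onto $X$. Let $\N$ be the double of $V$, smoothly embedded in some $\R^\nu$. The inclusion $X\subset\N$ is Lipschitz, so we may regard $G_j$ as a map into $\N$. There is a continuous retraction $\varrho:\N\to X$, and we choose a smooth map $\eta:\N\to\R/\Z$ within distance $1/4$ of $\eta_X\circ\varrho$.

Let $\delta_0$ be so small that two points of $\N$ at distance at most $\delta_0$ are joined by a unique minimizing geodesic, along which $\eta_X\circ\varrho$ varies by less than $1/4$. Given $v$ as in (P), we attach to $\overline\B{}^p$ a collar on which these geodesics join $v\vert_{\Sp^{p-1}}$ to $R(\gamma_0)$, and we apply the claim to the composition of the extended map with $\varrho$. The lifting obtained is bounded by $1/4$ on the collar, so it takes the value $j$ in $\B^p$. The lifting $H$ of $\eta\circ v$ that lies within $1/4$ of it satisfies (P).
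\end{proof}

\end{document}
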